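# One-sided decoupling in Banach spaces: dyadic martingales suffice, and the trace class decouples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that three properties of a Banach space coincide: upper decoupling for dyadic martingales, upper decoupling for all adapted sequences, and Garling's property UMD⁻. The passage from the dyadic constant $D$ to the other two costs $\exp(D^{2+o(1)})$, and this loss is unavoidable. The decoupling constant in $L^p$ is bounded independently of $p\ge1$. The trace class, and every predual of a von Neumann algebra, has these properties. This last result rests on a new theorem: an adapted sequence in a noncommutative $L^1$-space has an adapted row–column decomposition that is optimal up to an absolute constant. These results answer the three open problems of Cox and Geiss and four problems of Cox and Veraar.

## 1. Introduction

Let $X\neq\{0\}$ be a Banach space and $1\le p<\infty$. All sequences are finite. We write $(r_n)$ for independent random signs, independent of everything else.

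Let $(d_n)_{n\le N}\subset L^p(\Omega;X)$ be adapted to $(\mathcal F_n)$, and let $\kappa_n$ be the conditional law of $d_n$ given $\mathcal F_{n-1}$. The *decoupled sequence* $(e_n)$ of Kwapień and Woyczyński [KW] is defined on an extension of $\Omega$: given $\mathcal F_N$, the $e_n$ are independent with laws $\kappa_n$. Let $G_p(X)$, $U_p(X)$ and $D_p(X)$ be the best constants in

$$\Big\|\sum d_n\Big\|_p\le G_p\Big\|\sum e_n\Big\|_p\qquad\text{for all adapted sequences},$$

$$\Big\|\sum d_n\Big\|_p\le U_p\Big\|\sum r_nd_n\Big\|_p\qquad\text{for all martingale difference sequences},$$

$$\Big\|\sum \varepsilon_nv_n\Big\|_p\le D_p\Big\|\sum r_nv_n\Big\|_p\qquad\text{for all }v_n=v_n(\varepsilon_1,\dots,\varepsilon_{n-1}),$$

where the $\varepsilon_n$ are independent signs. The third inequality is the dyadic case of each of the others, so $1\le D_p\le\min(G_p,U_p)$. Finiteness of $G_p$ is the *decoupling property*, and finiteness of $U_p$ is *UMD⁻* [Ga]. In [CG] these two constants are written $D_p^{\rm gen}$ and $\mathrm{UMD}_p^+$.

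### Previous results

UMD spaces have the decoupling property, by McConnell [Mc] and Hitczenko. Cox and Veraar proved that $L^1(Y)$ has it when $Y$ is UMD [CV1], and that the property does not depend on $p\in(0,\infty)$ [CV2]. The bound $\sup_{p\ge1}G_p(X)<\infty$ is due to Hitczenko [Hi] for $X=\mathbb R$, and was extended to Hilbert spaces in [CV2].

Cox and Geiss [CG] showed that $D_p(X)<\infty$ is equivalent to the upper Burkholder–Davis–Gundy inequality for $X$-valued Brownian integrals. Yaroslavtsev [Y] noted that UMD⁻ implies decoupling and left the converse open.

To my knowledge the following questions have remained open.

1. Does $D_p<\infty$ imply $G_p<\infty$? Does it imply $U_p<\infty$? See [CV1, Problems 7, 8] and [CG, §9.4(b), (c)].
2. Is $G_p\le c_pD_p$ for all $X$? See [CG, §9.4(a)].
3. Does the decoupling property imply $\sup_{p\ge1}G_p<\infty$? See [CV1, Problem 13].
4. Does the trace class $S^1$ have the decoupling property? See [CV1, Problem 16].

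### New results

Below, $C$ denotes absolute constants, and $c_p,C_p>0$ depend only on $p$.

**Theorem 1.** *Let $1\le p<\infty$.*

*(a) For every Banach space with $D=D_p(X)<\infty$,*
$$\max\{G_p(X),U_p(X)\}\le\exp\big(C_pD^2\log(2D)\big).$$
*Thus dyadic decoupling, the decoupling property and UMD⁻ are equivalent.*

*(b) For every $N\ge2$ there is a finite-dimensional Banach lattice $X_N$ with*
$$D_p(X_N)\le C_p\sqrt{\log N},\qquad \min\{G_p(X_N),U_p(X_N)\}\ge c_pN .$$

Finiteness of $D_p$ and of $G_p$ does not depend on $p\in(0,\infty)$, by [CG, Proposition B.1] and [CV2]. So their equivalence also holds for $p<1$.

**Theorem 2.** *For every Banach space, $\sup_{p\ge1}G_p(X)\le4000\,G_1(X)$.*

**Theorem 3.** *If $X$ is the predual of a von Neumann algebra, in particular if $X=S^1$, then $X$ is UMD⁻ and $\sup_{p\ge1}G_p(X)\le C$.*

The $L^p$-norm of a Gaussian vector is at most $C\sqrt p$ times its $L^2$-norm. Hence, for simple predictable $H$ and all $p\geq1$,
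$$\Big\|\int H\,dW\Big\|_p\le C\,G_1(X)\sqrt p\;\big\|\,\|H\|_{\gamma(L^2(\mathbb R_+);X)}\big\|_p .$$
So whenever this inequality holds for one $p$, it holds for all $p$ with the optimal growth $\sqrt p$. In particular it holds in $S^1$.

Theorem 3 comes from a result on noncommutative filtrations. Let $\mathcal M$ be a von Neumann algebra with a finite normal faithful trace $\tau$. Let $\mathcal M_1\subset\dots\subset\mathcal M_N$ be unital von Neumann subalgebras. For sequences in $L^1(\mathcal M)$ put
$$\|a\|_{\rm col}=\tau\Big[\Big(\sum a_n^*a_n\Big)^{1/2}\Big],\qquad \|b\|_{\rm row}=\|(b_n^*)\|_{\rm col},\qquad K(x)=\inf_{x=a+b}\big(\|a\|_{\rm col}+\|b\|_{\rm row}\big).$$
A sequence is *adapted* if $x_n\in L^1(\mathcal M_n)$. Let $K^{\rm ad}(x)$ be the same infimum taken over adapted $a$ and $b$.

**Theorem 4.** *Every adapted sequence satisfies $K^{\rm ad}(x)\le4\sqrt2\,K(x)$.*

Restricting the infimum to martingale difference sequences $a,b$ gives the Hardy space norm $\|\cdot\|_{\mathcal H^1}$ of Pisier and Xu [PX].

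**Corollary 5.** *For noncommutative martingale differences, with absolute constants,*
$$\|d\|_{\mathcal H^1}\asymp K(d)\asymp\mathbb E\Big\|\sum r_nd_n\Big\|_{L^1(\mathcal M)}\asymp\max_{\pm}\Big\|\sum\pm d_n\Big\|_{L^1(\mathcal M)} .$$

The equivalence of the second and fourth quantities is asserted in [PX, Remark 2.9(i)]. It is deduced there from the Khintchine inequality and the estimate $\|\sum d_n\|_1\le C\|d\|_{\mathcal H^1}$. That estimate controls only decompositions into martingale differences, so one must still pass from arbitrary decompositions to adapted ones. For $1<p<2$ this is done by Stein's inequality, which fails at $p=1$. I know of no earlier proof of this step, and Theorem 4 supplies it.

## 2. Conventions

For a random sequence $x=(x_n)$ in $L^p(\Omega;X)$ write
$$[x]=\Big\|\sum r_nx_n\Big\|_p .$$
Products of sequences are taken termwise. We use three facts.

**Contraction.** If $\lambda_n,\mu_n$ are real random variables with $|\lambda_n|\le|\mu_n|$, then $[\lambda x]\le[\mu x]$.

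**Jensen.** For every $\sigma$-algebra $\mathcal G$ we have $[\mathbb E(x|\mathcal G)]\le[x]$.

**Symmetric sequences** [CG, Theorem 6.6(iii)]. If each $z_n$ is conditionally symmetric given $z_1,\dots,z_{n-1}$, then
$$\Big\|\sum z_n\Big\|_p\le D_p(X)\,[z].\tag{1}$$

To see (1), take independent signs $\varepsilon_n$ and put $v_n=\varepsilon_nz_n$. Then $\varepsilon_n$ is independent of $(v_1,\dots,v_n,\varepsilon_1,\dots,\varepsilon_{n-1})$. So the joint law can be realized with $v_n$ a function of $\varepsilon_1,\dots,\varepsilon_{n-1}$ and of auxiliary variables independent of all the signs. Conditioning on the auxiliary variables gives (1).

Two adapted sequences are *tangent* if their $n$th terms have the same conditional law given the $(n-1)$st $\sigma$-algebra, for every $n$. If $e$ is the decoupled sequence of $d$, put $\widehat{\mathcal F}_n=\mathcal F_n\vee\sigma(e_1,\dots,e_n)$. Given $\widehat{\mathcal F}_{n-1}$, the variables $d_n,e_n$ are independent with law $\kappa_n$. Thus $d$ and $e$ are tangent, and $d-e$ is conditionally symmetric.

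## 3. Proof of Theorem 1(a)

Fix $p$ and assume $D=D_p(X)<\infty$. Inequality (1) applies to $d-e$, so the main task is to compare $[d]$ with $[e]$.

For $t\ge0$, let $\eta^t=(\eta^t_n)$ be independent $\{0,1\}$-valued variables of mean $e^{-t}$, independent of everything else. The product of independent sequences $\eta^s$ and $\eta^t$ has the law of $\eta^{s+t}$. In particular $[\eta^tx]$ is nonincreasing in $t$.

**Lemma 6.** *There is $1\le q\le C_pD^2$ such that, for all $x$ and all $t\ge0$,*
$$e^{-t}[x]\le[\eta^tx]\le2e^{-t/q}[x].$$

*Proof.* The first inequality is Jensen's. For the second, let $V_n$ be independent and uniform on $\Sigma=\{-1,1\}^k$, independent of $x$ and $r$. Define $J:\ell^\infty(\Sigma)\to L^p(X)$ by $Jc=\sum r_nc(V_n)x_n$. By contraction,
$$[\eta^{k\log2}x]\,\|c\|_\infty\le\|Jc\|\le[x]\,\|c\|_\infty .$$

We use Garling's martingale [Ga]. For $j\le k$ put $w_j(s)=s_j1_{\{s_i=\varepsilon_i\text{ for all }i<j\}}$. Then
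$$\Big\|\sum\varepsilon_jw_j\Big\|_\infty=k,\qquad\Big\|\sum r'_jw_j\Big\|_\infty\le1+\max_m\Big|\sum_{j\le m}r'_j\varepsilon_j\Big|,$$
where $r'$ is a new sequence of signs. The last expression has $L^p$-norm at most $C_p\sqrt k$.

By Fubini, $D_p(L^p(X))=D$. Applying this to the vectors $Jw_j$ gives
$$k\,[\eta^{k\log2}x]\le C_pD\sqrt k\,[x].$$
For $k=\lceil4C_p^2D^2\rceil$ we obtain $[\eta^{k\log2}x]\le\frac12[x]$ for all $x$. Iteration proves the lemma with $q=k$. ∎

The next proposition says that the terms of a predictable sequence selected by tails are controlled by those selected by heads. The idea is to discard most tails and encode each surviving tail as a run of $k$ plus signs. Such a run contributes a factor $k$ to a martingale, but typically only $\sqrt k$ to its decoupled version.

**Proposition 7.** *Let $a_n$ be uniform on $\{0,1\}$, $\mathcal F_n$-measurable and independent of $\mathcal F_{n-1}$. Let $v_n\in L^p(\mathcal F_{n-1};X)$. Then*
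$$[(1-a)v]\le L\,[av],\qquad\text{where } L=2D(2qm)^m,\quad m=80D^2 .$$

*Proof.* Put $A=[av]$ and $\Phi(t)=[\eta^t(1-a)v]$. We may assume $\Phi(0)>0$. The function $\Phi$ is nonincreasing, and Lemma 6 gives
$$e^{-s}\Phi(t)\le\Phi(t+s)\le2e^{-s/q}\Phi(t).\tag{2}$$
In particular $\Phi$ is positive and continuous.

*Step 1: an integral inequality.* We show that
$$\Phi(t)\le DA+\frac{2D}{\sqrt t}\int_0^\infty\Phi(t+s^2/2)\,ds\qquad(t\ge3).\tag{3}$$

Fix an integer $k\ge1$. Put $t_k=\log(2^k-1)$, $\eta=\eta^{t_k}$ and $b_n=a_n+(1-a_n)\eta_n$. Using fresh randomness for each $n$, choose a string of signs $(\varepsilon_{n,1},\dots,\varepsilon_{n,k})$ as follows.

- If $a_n=0$ and $\eta_n=1$, take the string $(1,\dots,1)$.
- If $a_n=1$, choose uniformly among the other $2^k-1$ strings.
- If $b_n=0$, choose uniformly among all strings.

Since $\mathbb P(a_n=0\mid b_n=1)=2^{-k}$, the string is uniform and independent of $b_n$. The string and $b_n$ are jointly independent of the $\sigma$-algebra generated by $\mathcal F_{n-1}$, the sequence $r$, and the auxiliary variables of earlier stages. Hence the sequence $(\varepsilon_{n,j}r_nb_nv_n)_{n,j}$, in lexicographic order, is conditionally symmetric. By (1),
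$$[Sbv]\le D\,[S'bv].$$
Here $S_n=\sum_j\varepsilon_{n,j}$, and the $S'_n$ are independent sums of $k$ signs, independent of everything else.

Since $S_n=k$ when $\eta_n(1-a_n)=1$, contraction gives $[Sbv]\ge k\Phi(t_k)$. Since $|S'_n|\le k$ and $S'$ is symmetric,
$$[S'bv]\le kA+2[(S')_+\,\eta(1-a)v].$$
Write $(S'_n)_+=\int_0^\infty1_{\{S'_n>u\}}\,du$ and use $\mathbb P(S'_n>u)\le e^{-u^2/2k}$. By Minkowski's inequality, the last bracket is at most $\int_0^\infty\Phi(t_k+u^2/2k)\,du$. Therefore
$$\Phi(t)\le DA+\frac{2D}{\sqrt k}\int_0^\infty\Phi(t+s^2/2)\,ds\tag{4}$$
holds for $t=t_k$.

For $t>t_k$, apply this case to $\eta^{t-t_k}v$ in place of $v$, with the new multipliers included in $\mathcal F_0$. This translates $\Phi$ and does not increase $A$. So (4) holds for all $t\ge t_k$. For $t\ge3$ take $k=\lceil t\rceil$. Then $t_k\le(t+1)\log2\le t$, and (3) follows.

*Step 2: a maximum principle.* By (2), the function $t^m\Phi(t)$ attains its maximum over $[3,\infty)$ at some $t_*$. Then $\Phi(t_*+u)\le(1+u/t_*)^{-m}\Phi(t_*)$ for $u\ge0$. Moreover,
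$$\int_0^\infty\Big(1+\frac{s^2}{2t_*}\Big)^{-m}ds\le\int_0^\infty\frac{ds}{1+ms^2/(2t_*)}=\pi\sqrt{\frac{t_*}{2m}} .$$
So (3) gives $\Phi(t_*)\le DA+\frac{\pi}{\sqrt{40}}\Phi(t_*)$, and hence $\Phi(t_*)\le2DA$.

If $t_*\ge6$, maximality and (2) give
$$2^{-m}\Phi(t_*/2)\le\Phi(t_*)\le2e^{-t_*/(2q)}\Phi(t_*/2),$$
so $t_*\le2q(m+1)\log2$. In all cases $t_*\le2qm$. Finally,
$$\Phi(0)\le e^3\Phi(3)\le e^3(t_*/3)^m\Phi(t_*)\le2D(2qm)^mA.\qquad∎$$

**Proposition 8.** *Any two tangent sequences $d,e$ in $L^p(X)$ satisfy $[e]\le2L[d]$.*

*Proof.* Let $(\mathcal F_n)$ be the filtration. Take fair $\{0,1\}$-valued coins $a_n$, independent of each other and of $\mathcal F_N$, and put $v_n=a_nd_n+(1-a_n)e_n$. Define a filtration by
$$\mathcal G_{n-1}=\mathcal F_{n-1}\vee\sigma(a_1,\dots,a_{n-1},v_n)\quad(n\le N),\qquad\mathcal G_N=\mathcal F_N\vee\sigma(a).$$
By tangency, the conditional law of $v_n$ given $\mathcal F_{n-1},a_1,\dots,a_n$ does not depend on $a_n$. So $a_n$ is independent of $\mathcal G_{n-1}$. Jensen's inequality, Proposition 7 and contraction give
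$$\tfrac12[e]\le[(1-a)e]=[(1-a)v]\le L[av]=L[ad]\le L[d].\qquad∎$$

*Proof of Theorem 1(a).* Let $e$ be the decoupled sequence of $d$. Subtract $\mathbb E(d_n|\mathcal F_{n-1})$ from both $d_n$ and $e_n$ to obtain tangent sequences $d^0,e^0$. By (1) and Proposition 8, applied in both directions,
$$\Big\|\sum(d_n-e_n)\Big\|_p\le D[d^0-e^0]\le D(1+2L)\min\{[d^0],[e^0]\}.\tag{5}$$

If $d$ is a martingale difference sequence, then $d^0=d$ and $\sum d_n=\mathbb E(\sum(d_n-e_n)|\mathcal F_N)$. Thus $U_p\le D(1+2L)$.

For general $d$, let $e'$ be a copy of $e$ that is conditionally independent of $e$ given $\mathcal F_N$. Jensen's inequality and conditional symmetry give
$$[e^0]\le[e-e']=\Big\|\sum(e_n-e'_n)\Big\|_p\le2\Big\|\sum e_n\Big\|_p .$$
Hence (5) yields $G_p\le1+2D(1+2L)$. Since $\log L\le C_pD^2\log(2D)$, the proof is complete. ∎

## 4. Proof of Theorem 1(b)

Let $I$ be a finite set, and let $|x|_1$ denote the $\ell^1$-norm on $\mathbb R^I$.

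**Lemma 9.** *If a lattice norm on $X=\mathbb R^I$ satisfies $|x|_1\le\|x\|\le R|x|_1$, then $D_1(X)\le\sqrt2\,(2+\sqrt{2\log R})$.*

*Proof.* First let $f=\sum\varepsilon_nv_n$ be a scalar dyadic martingale, and put $S=(\sum v_n^2)^{1/2}$. We use the method of mixtures from the theory of self-normalized sums. The exponential supermartingale gives $\mathbb E[\cosh(\theta f)e^{-\theta^2S^2/2}]\le1$, that is,
$$\mathbb E\big[(\cosh(\theta f)-1)e^{-\theta^2S^2/2}\big]\le\mathbb E\big[1-e^{-\theta^2S^2/2}\big].$$
Integrating against $\sqrt{2/\pi}\,\theta^{-2}d\theta$ on $(0,\infty)$ gives $\mathbb E[S\psi(|f|/S)]\le\mathbb ES$, where
$$\psi(u)=\sqrt{2/\pi}\int_0^\infty(\cosh(\theta u)-1)e^{-\theta^2/2}\,\frac{d\theta}{\theta^2}=\int_0^u(u-s)e^{s^2/2}ds .$$
The second equality follows by differentiating twice. On $\{S=0\}$ we have $f=0$, and the integrand is read as $0$.

Put $\lambda=1+\sqrt{2\log R}$. Restricting the last integral to $[\lambda-1,\lambda]$ shows that $\psi(u)\ge R(u-\lambda)_+$. Thus $R\,\mathbb E(|f|-\lambda S)_+\le\mathbb ES$.

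For $X$-valued $f$, define $S$ coordinatewise and apply this in each coordinate:
$$\mathbb E\|f\|\le\lambda\mathbb E\|S\|+R\,\mathbb E\big|(|f|-\lambda S)_+\big|_1\le(\lambda+1)\mathbb E\|S\| .$$
Khintchine's inequality gives $S\le\sqrt2\,\mathbb E_r|\sum r_nv_n|$ coordinatewise. Hence $\|S\|\le\sqrt2\,\mathbb E_r\|\sum r_nv_n\|$. ∎

Let $I$ be the disjoint union of two trees.

- $I_1$ consists of the words of length $1,\dots,N$ over $\{1,\dots,N\}$. Let $\mathcal B_1$ be the family of its branches.
- $I_2$ consists of the binary words of length $0,\dots,N-1$. Let $\mathcal B_2$ consist of the sets $B_s=\{(s_1,\dots,s_{n-1}):s_n=0\}$ for $s\in\{0,1\}^N$.

Let $X_N=\mathbb R^I$, with unit vectors $u_i$ and norm
$$\|x\|=|x|_1+N\max_{B\in\mathcal B_1\cup\mathcal B_2}\sum_{i\in B}|x_i| .$$
The proof of [CG, Proposition B.1] gives $D_p\le C_pD_1$. So Lemma 9 with $R=N+1$ yields $D_p(X_N)\le C_p\sqrt{\log N}$.

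**Lower bound for $G_p$.** Let $\omega_n,\omega'_n$ be independent and uniform on $\{1,\dots,N\}$. The sequence $d_n=u_{(\omega_1,\dots,\omega_n)}$ has decoupled sequence $e_n=u_{(\omega_1,\dots,\omega_{n-1},\omega'_n)}$. Clearly $\|\sum d_n\|\ge N^2$.

If a branch contains the words indexing $e_n$ and $e_{n'}$ with $n<n'$, then $\omega_n=\omega_n'$. Hence $\|\sum e_n\|\le N(2+Z)$, where $Z=\#\{n:\omega_n=\omega'_n\}$. Since $\mathbb Ee^Z\le e^{e-1}$, we get $G_p(X_N)\ge c_pN$.

**Lower bound for $U_p$.** Put $M=N^2$. For $n\le N$ and $j\le M$, let $\xi_{n,j}$ be independent Bernoulli variables of mean $1/M$. Put $a_n=\max_j\xi_{n,j}$ and $v_n=u_{(a_1,\dots,a_{n-1})}$, with the word taken in $I_2$. Consider the martingale differences
$$d_{n,j}=\chi_{n,j}(\xi_{n,j}-1/M)v_n,\qquad\chi_{n,j}=\prod_{i<j}(1-\xi_{n,i}).$$
When $a_n=0$ we have $\sum_jd_{n,j}=-v_n$, and this event has probability at least $1/4$. Testing the norm on $B_a$ gives $\mathbb E\|\sum d_{n,j}\|\ge N^2/4$.

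On the other hand,
$$\sum_{n,j} r_{n,j}d_{n,j}=\sum_n\pm a_nv_n-\frac1M\sum_n\Big(\sum_jr_{n,j}\chi_{n,j}\Big)v_n .$$
The support of the first sum meets any $B_s$ at most once, namely at the first disagreement between $s$ and $a$. So the first sum has norm at most $2N$. By Khintchine's inequality, the second term has $L^p$-norm at most $C_pN(N+1)M^{-1/2}=C_p(N+1)$. Thus $U_p(X_N)\ge c_pN$. ∎

## 5. Proof of Theorem 2

The symmetrization and the good-$\lambda$ scheme below follow Hitczenko [Hi]. The new step is to apply $L^1$-decoupling under a conditioned measure, and to pay for the change of measure in relative entropy. This is in the spirit of Marton's transportation method.

Put $G=G_1(X)$, assumed finite. Suppose first that every $\kappa_n$ is symmetric. Let $f_n,g_n$ be the partial sums of $d,e$. A star denotes the maximum of the norms, as in $f^*=\max_n\|f_n\|$. Let $\mathbb E',\mathbb P'$ denote conditioning on $\mathcal F_N$, and put
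$$T_n=(\mathbb E'\|g_n\|^p)^{1/p}.$$
The sequence $(T_n)$ is nondecreasing, and $T_n$ is $\mathcal F_{n-1}$-measurable.

**Lemma 10.** *If $d^*\le1$ and $T_N\le1$ almost surely, then $\mathbb P(f^*>64G)\le e^{-2p}$.*

*Proof.* By symmetry, $\mathbb E'\|g_N-g_j\|^p\le1$ for every $j$. Lévy's inequality gives
$$\mathbb P'\Big(\max_{n>j}\|g_n-g_j\|>15\Big)\le2\cdot15^{-p}\le e^{-2p}.$$
Under $\mathbb P'$ the increments are independent and have norm at most $1$. Stopping when $\|g_n\|$ first exceeds $16(i-1)$ gives, by induction, $\mathbb P'(g^*>16i)\le e^{-2pi}$ for integers $i\ge0$. Consequently
$$\mathbb E'\exp(p\|g_N\|/16)\le2e^p\le e^{2p}.\tag{6}$$

Let $B=\{\|f_N\|>64G\}$, suppose $\mathbb P(B)>0$, and put $Q=\mathbb P(\cdot|B)$. Let $\nu_n$ be the conditional law of $d_n$ given $\mathcal F_{n-1}$ under $Q$. Write $H$ for relative entropy. The chain rule along the filtration and the data processing inequality give
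$$\mathbb E_Q\sum_nH(\nu_n|\kappa_n)\le H(Q|\mathbb P)=\log\frac1{\mathbb P(B)} .$$

Apply the entropy inequality $\int\varphi\,d\nu\le\log\int e^\varphi d\kappa+H(\nu|\kappa)$ to $\nu=\bigotimes\nu_n$ and $\kappa=\bigotimes\kappa_n$. With (6), it gives
$$\frac p{16}\int\Big\|\sum x_n\Big\|\,d\nu(x)\le2p+\sum_nH(\nu_n|\kappa_n)\qquad Q\text{-a.s.}$$
Under $Q$, the decoupled sequence of $d$ has conditional law $\nu$. So the definition of $G$ yields
$$64G\le\mathbb E_Q\|f_N\|\le16G\Big(2+\frac1p\log\frac1{\mathbb P(B)}\Big).$$
Thus $\mathbb P(B)\le e^{-2p}$. To replace $\|f_N\|$ by $f^*$, stop $f$ when its norm first exceeds $64G$. This preserves the hypotheses. ∎

Now drop the boundedness assumptions. Fix $\lambda>0$, put $\delta=1/(64G)$, and let $\mu=\min\{n:\|f_n\|>\lambda\}$. The sequence
$$\tilde d_n=d_n1_{\{\mu<n,\ T_n\le\delta\lambda,\ \|d_n\|\le\delta\lambda\}}$$
is conditionally symmetric. Its decoupled sequence $\tilde e$ is given by the same formula with $e_n$ in place of $d_n$. The set $\{n:T_n\le\delta\lambda\}$ is an initial segment, so symmetry and contraction give $\mathbb E'\|\sum\tilde e_n\|^p\le(\delta\lambda)^p$.

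Apply Lemma 10 to $(\tilde d_n/\delta\lambda)_{n>j}$, conditionally on each event $\{\mu=j\}$. The partial sums $\tilde f_n$ then satisfy $\mathbb P(\tilde f^*>\lambda)\le e^{-2p}\mathbb P(f^*>\lambda)$. If $f^*>3\lambda$ and $T_N\vee d^*\le\delta\lambda$, then $\|f_\mu\|\le2\lambda$, and so $\tilde f^*>\lambda$. Therefore
$$\mathbb P(f^*>3\lambda)\le e^{-2p}\mathbb P(f^*>\lambda)+\mathbb P(T_N\vee d^*>\delta\lambda).$$
Integrating against $p\lambda^{p-1}d\lambda$ and taking $p$th roots gives
$$(\tfrac13-e^{-2})\|f^*\|_p\le64G\,(\|T_N\|_p+\|d^*\|_p).$$

We have $\|T_N\|_p=\|g_N\|_p$. Tangent sequences satisfy $\mathbb P(d^*>t)\le2\mathbb P(e^*>t)$ by [KW, Theorem 5.2.1]. Lévy's inequality gives $\mathbb P(e^*>t)\le2\mathbb P(\|g_N\|>t)$. Hence $\|d^*\|_p\le4\|g_N\|_p$, and
$$\|f^*\|_p\le1920\,G\,\|g_N\|_p .\tag{7}$$

For an arbitrary adapted sequence $d$, apply (7) to the conditionally symmetric sequence $d-e$. Its decoupled sequence is $e'-e''$, where $e',e''$ are further conditionally independent copies of $e$. We obtain $\|\sum d_n\|_p\le(1+3840G)\|\sum e_n\|_p$. ∎

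## 6. Proof of Theorem 4

We construct the decomposition by a differential equation that reads $x_1,x_2,\dots$ in order. A potential function compares it with an arbitrary decomposition, as in the competitive analysis of online algorithms. Factorizations of the form $x=\rho y+y\rho$ are familiar from noncommutative Khintchine inequalities [PR]. Here the weight $\rho$ evolves in time.

In this section $\|\cdot\|_1$ and $\|\cdot\|_2$ are the norms associated with $\tau$, and $\|\cdot\|$ is the operator norm.

### Reductions

Both $K$ and $K^{\rm ad}$ are seminorms on adapted sequences, dominated by $\sum\|x_n\|_1$. By density we may assume $x_n\in\mathcal M_n$. We may also compute $K(x)$ using only bounded decompositions $x_n=g_n+h_n$.

In $M_2(\mathcal M)$, with trace $\mathrm{Tr}\otimes\tau$, put
$$\tilde x_n=\begin{pmatrix}0&x_n\\x_n^*&0\end{pmatrix},\qquad c_n=\begin{pmatrix}0&g_n\\h_n^*&0\end{pmatrix}.$$
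Then $\tilde x_n=c_n+c_n^*$ and $\|c\|_{\rm col}=\|g\|_{\rm col}+\|h\|_{\rm row}$.

Conversely, suppose $\tilde x_n=a_n+a_n^*$ with $a$ adapted. Replace $a_n$ by its off-diagonal part $\frac12(a_n-Ja_nJ)$, where $J=\mathrm{diag}(1,-1)$. This does not increase $\|a\|_{\rm col}$, and it produces an adapted decomposition of $x$ of cost at most $\|a\|_{\rm col}$.

It therefore suffices to prove the following statement.

> If $x_n=x_n^*\in\mathcal M_n$ and $x_n=c_n+c_n^*$ with $c_n\in\mathcal M$, then
> $$\inf\{\|a\|_{\rm col}:a_n\in\mathcal M_n,\ a_n+a_n^*=x_n\}\le4\sqrt2\,\|c\|_{\rm col}.$$

### Step 1: the flow

For positive invertible $\rho$, the map $\Lambda_\rho(y)=\rho y+y\rho$ has inverse
$$\Lambda_\rho^{-1}(z)=\int_0^\infty e^{-s\rho}ze^{-s\rho}\,ds .$$
This inverse preserves positivity and has norm at most $\frac12\|\rho^{-1}\|$. It also satisfies
$$\tau(\Lambda_\rho^{-1}z)=\tfrac12\tau(\rho^{-1}z).\tag{8}$$

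For $t\in(n-1,n]$ put $x(t)=x_n$ and $c(t)=c_n$. Fix $\epsilon>0$ and solve, successively on these intervals,
$$\rho'=y\rho y+2\Lambda_\rho^{-1}(\rho y^2\rho),\qquad y=\Lambda_\rho^{-1}(x),\qquad\rho(0)=\epsilon1.\tag{9}$$

On the $n$th interval, the right side is a smooth function of $\rho$ on the open cone of positive invertible elements in the self-adjoint part of $\mathcal M_n$. It is positive because $y=y^*$. So $\rho$ increases, $\rho\ge\epsilon1$, and $\|y\|\le\|x\|/(2\epsilon)$.

Since $\Lambda_\rho^{-1}(\rho^2)=\rho/2$, we also have $\|\rho'\|\le2\|y\|^2\|\rho\|$. By Gronwall's inequality the solution exists on all of $[0,N]$. It satisfies $\rho(t),y(t)\in\mathcal M_n$ for $t\le n$.

Define
$$a_n=\int_{n-1}^ny\rho\,dt\in\mathcal M_n .$$
Since $\rho y+y\rho=x$, we have $a_n+a_n^*=x_n$.

### Step 2: the cost

Put $w(t)=\tau(y\rho y)$ and $W=\int_0^Nw\,dt$. By (8) and (9), $\tau(\rho)'=2w$. Thus
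$$\tau(\rho(N))=\epsilon\tau(1)+2W.\tag{10}$$
Since $\rho(N)^{-1}\le\rho(t)^{-1}$, convexity gives
$$\sum_n\|a_n\rho(N)^{-1/2}\|_2^2\le\int_0^N\tau\big(y\rho\,\rho(N)^{-1}\rho y\big)\,dt\le W .$$
The column matrix $(a_n)$ is the product of the column $(a_n\rho(N)^{-1/2})$ and $\rho(N)^{1/2}$. Hölder's inequality therefore gives
$$\|a\|_{\rm col}^2\le W\big(\epsilon\tau(1)+2W\big).\tag{11}$$

### Step 3: comparison with $c$

Put
$$\sigma=\Big(\epsilon^21+\sum c_n^*c_n\Big)^{1/2},\qquad V=\tau(\sigma),\qquad\theta(t)=(\rho(t)^2+\sigma^2)^{1/2}.$$
Then
$$V\le\|c\|_{\rm col}+\epsilon\tau(1),\qquad\int_0^N\|c(t)\sigma^{-1/2}\|_2^2\,dt\le V.\tag{12}$$
We have $\theta^2\ge\rho^2$ and $\theta^2\ge\sigma^2$. Operator monotonicity of the square root gives $\theta\ge\rho$ and $\theta\ge\sigma$. Hence
$$\rho\theta^{-1},\qquad\rho^{1/2}\theta^{-1/2},\qquad\sigma^{1/2}\theta^{-1/2}\qquad\text{are contractions.}\tag{13}$$

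Use the real inner product $\langle g,h\rangle=\operatorname{Re}\tau(g^*h)$, and set
$$u=y\rho^{1/2},\qquad\alpha=\rho\theta^{-1}u,\qquad\beta=u\,\rho^{1/2}\theta^{-1}\rho^{1/2}.$$
Then $\|u\|_2^2=w$, and (13) gives $\|\alpha\|_2^2\le w$ and $\|\beta\|_2^2\le w$. We need two inner products.

First, (9) gives
$$\Lambda_\theta(\theta')=(\rho^2)'=\Lambda_\rho(\rho')=\rho y\rho y+y\rho y\rho+2\rho y^2\rho .$$
By (8) and the trace property,
$$\tau(\theta)'=\operatorname{Re}\tau(\theta^{-1}y\rho y\rho)+\tau(\theta^{-1}\rho y^2\rho)=\langle u,\alpha\rangle+\langle u,\beta\rangle.\tag{14}$$

Second, let $z=\theta^{-1}\rho y\rho\theta^{-1}$, which is self-adjoint. Since $\rho y+y\rho=x=c+c^*$,
$$\langle\alpha,\beta\rangle=\operatorname{Re}\tau(\rho yz)=\tfrac12\tau(xz)=\operatorname{Re}\tau(cz).$$
Moreover,
$$\sigma^{1/2}z=(\sigma^{1/2}\theta^{-1/2})(\theta^{-1/2}\rho^{1/2})\,u^*\,(\rho\theta^{-1}).$$
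So $\|\sigma^{1/2}z\|_2\le\sqrt w$ by (13). The Cauchy–Schwarz inequality gives
$$\langle\alpha,\beta\rangle\le\sqrt w\,\|c\sigma^{-1/2}\|_2.\tag{15}$$

Expanding a square and using (14) and (15), we find
$$0\le\|2u-\alpha-\beta\|_2^2\le6w-4\tau(\theta)'+2\sqrt w\,\|c\sigma^{-1/2}\|_2 .$$
Integrate over $[0,N]$ and use (12):
$$2\big(\tau(\theta(N))-\tau(\theta(0))\big)\le3W+\sqrt{WV}.$$

Now $\theta(N)\ge\rho(N)$ and $\theta(0)\le\epsilon1+\sigma$. By (10), the left side is at least $4W-2V$. Thus $W\le2V+\sqrt{WV}$, which implies $W\le4V$.

Substitute this into (11), use (12), and let $\epsilon\to0$. We obtain $\limsup_{\epsilon\to0}\|a\|_{\rm col}\le4\sqrt2\,\|c\|_{\rm col}$. ∎

## 7. Proofs of Corollary 5 and Theorem 3

Let $\mathcal E_n$ be the trace-preserving conditional expectation onto $\mathcal M_n$, and put $\mathcal E_0=0$. We use three known inequalities, together with the row versions of the last two.

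- **Lust-Piquard and Pisier [LPP].** Every sequence satisfies $K(x)\le C\,\mathbb E\|\sum r_nx_n\|_1$.
- **Pisier and Xu [PX, Appendix].** Martingale differences satisfy $\|\sum d_n\|_1\le C\|d\|_{\rm col}$.
- **The noncommutative Lépingle–Yor inequality [Q].** Adapted sequences satisfy $\|(\mathcal E_{n-1}a_n)\|_{\rm col}\le C\|a\|_{\rm col}$.

*Proof of Corollary 5.* If $d=a+b$ is an adapted decomposition, then
$$d_n=(a_n-\mathcal E_{n-1}a_n)+(b_n-\mathcal E_{n-1}b_n)$$
is a decomposition into martingale differences. So $\|d\|_{\mathcal H^1}\le CK^{\rm ad}(d)$. Theorem 4 now closes the chain
$$\|d\|_{\mathcal H^1}\lesssim K^{\rm ad}(d)\lesssim K(d)\lesssim\mathbb E\Big\|\sum r_nd_n\Big\|_1\le\max_\pm\Big\|\sum\pm d_n\Big\|_1\lesssim\|d\|_{\mathcal H^1}.\qquad∎$$

*Proof of Theorem 3.* Suppose first that $\mathcal M$ has a finite normal faithful trace. An $L^1(\mathcal M)$-valued martingale is a noncommutative martingale for the algebras $L^\infty(\mathcal F_n)\bar\otimes\mathcal M$. Corollary 5 gives
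$$D_1(L^1(\mathcal M))\le U_1(L^1(\mathcal M))\le C.$$

Each inequality defining $D_1$ involves only finitely many vectors. So the bound passes to subspaces and to closures of increasing unions. Applied to matrix algebras, this gives $D_1(S^1)\le C$.

For a general von Neumann algebra, any finitely many normal functionals are supported in a $\sigma$-finite corner. We apply Haagerup's reduction theorem [HJX, Theorem 3.1] to that corner. It states that the predual embeds isometrically in the closure of an increasing union of $L^1$-spaces of finite traces. Thus $D_1(X)\le C$ for every predual $X$.

Theorem 1(a) now shows that $X$ is UMD⁻ and that $G_1(X)\le C$. Theorem 2 gives the bound for all $p\ge1$. ∎
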